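\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\avg}{\mathbb{E}}

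\begin{document}

\title[Level aspect subconvexity for $\GL(n+1)\times\GL(n)$]{Relative Trace Formula and Level Aspect Subconvexity for $\GL(n+1)\times\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq2$. Let $\pi$ and $\pi'$ be cuspidal representations of $\GL(n+1)$ and $\GL(n)$ over $\Q$ with the same conductor $q$ and with bounded archimedean parameters. We prove a subconvex bound for $L(1/2,\pi\times\pi')$ whenever the product of the central characters is primitive modulo $q$. The conductor $q$ is arbitrary, and in particular it may be prime. The Ramanujan conjecture is not assumed. The proof amplifies a relative trace formula whose automorphic weight is itself a newform of level $q$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Put $G=\GL(n+1)$ and $G'=\GL(n)$, and embed $G'$ in $G$ by $\iota(h)=\diag(h,1)$. Let $\pi$ and $\pi'$ be unitary cuspidal representations of $G$ and $G'$ over $\Q$. The convexity bound for the finite part of their Rankin--Selberg $L$-function is
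$$
L(1/2,\pi\times\pi')\ll C(\pi\times\pi')^{1/4+\eps},
$$
where $C$ is the analytic conductor. The subconvexity problem asks for an exponent below $1/4$.

Yang \cite{Yan23a} approaches these central values through the spectral and geometric expansions of
\begin{equation}\label{rtf}
\int_{[G']}\int_{[G']}\mathrm{K}^f(\iota(h),\iota(h'))\,\phi'(h)\overline{\phi'(h')}\,dh\,dh',\qquad \phi'\in\pi',
\end{equation}
where $\mathrm{K}^f$ is an automorphic kernel on $G$. For a fixed unramified $\pi'$ he evaluates the second moment of $L(1/2,\pi\times\pi')$ over the roughly $q^n$ representations $\pi$ of level $q$. Subconvexity is among his motivations, and an amplified form of \eqref{rtf} does give it in the $t$-aspect \cite{Yan23b}. In the level aspect, however, $\pi\times\pi'$ has conductor only $q^n$. The second moment bounds a single central value by $q^{n/2+\eps}$, which is the square of the convexity bound.

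The numerology changes if $\pi'$ also has level $q$. The family still has about $q^n$ members, but the conductor is now typically $q^{2n}$. So the second moment is exactly of convexity strength, and one can hope to go further by amplification. There are two obstacles.

The first is that the weight $\phi'$ now varies with $q$. Its rapid decay is not uniform, and the noncompactness of $[G']$ has to be controlled in another way.

The second is that the regular orbital integrals no longer vanish for large $q$, as they do in \cite{Yan23a}. The volume bounds of Nelson and Marshall are not available either. They concern microlocalized vectors, which need a highly ramified place with no conductor drop. For prime $q$, our representations have depth zero, and all but at most two parameters of each are unramified.

We overcome both obstacles in every rank.

\subsection{Subconvexity for $\GL(n+1)\times\GL(n)$}
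For an integer $q\geq1$ put
$$
q_*=\prod_{p^k\parallel q}p^{\max(1,\lfloor k/2\rfloor)}.
$$
Thus $q_*=q$ for squarefree $q$, and $q_*\geq q^{1/3}$ always.

\begin{thmx}\label{A}
Let $n\geq2$, $T\geq1$ and $\eps>0$. Let $\pi$ and $\pi'$ be unitary cuspidal representations of $\GL(n+1)$ and $\GL(n)$ over $\Q$, with central characters $\omega$ and $\omega'$, whose archimedean analytic conductors are at most $T$. Suppose that $\pi$, $\pi'$ and $\omega\omega'$ all have arithmetic conductor $q$. Then $\pi\times\pi'$ has arithmetic conductor $q^{2n}$, and
\begin{equation}\label{main}
L(1/2,\pi\times\pi')\ll_{n,T,\eps}q^{\frac n2+\eps}\,q_*^{-\frac{1}{10(n+1)(2n+1)}}.
\end{equation}
In particular,
$$
L(1/2,\pi\times\pi')\ll_{n,T,\eps}C(\pi\times\pi')^{\frac14-\frac{1}{60n(n+1)(2n+1)}+\eps}.
$$
\end{thmx}

\begin{corx}[Prime Level]\label{B}
Let $\pi$ and $\pi'$ be unitary cuspidal representations of $\GL(n+1)$ and $\GL(n)$ of prime conductor $q$, with archimedean analytic conductors at most $T$. Unless $\omega\omega'$ is unramified at $q$,
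$$
L(1/2,\pi\times\pi')\ll_{n,T,\eps}q^{\frac n2-\frac{1}{10(n+1)(2n+1)}+\eps}.
$$
\end{corx}

Here is an arithmetic example of degree six.

\begin{corx}[Artin Twists]\label{C}
Let $E$ be a quartic field with squarefree discriminant $D$, and write $\zeta_E(s)=\zeta(s)L(s,\varrho_E)$. If $f$ is a holomorphic newform of weight $k$, level $|D|$ and trivial character, then
$$
L(1/2,f\times\varrho_E)\ll_{k,\eps}|D|^{1-\frac1{150}+\eps}.
$$
\end{corx}

\begin{remark}
\begin{enumerate}
\item[(i).] Twisting $\pi$ by $|\det|^{it}$ gives \eqref{main} at $1/2+it$ for bounded $t$.
\item[(ii).] For prime $q$ and a given $\pi$, exactly one of the $q-1$ possible nebentypus characters of $\pi'$ is excluded. For that character the conductor of the pair falls to $q^{2n-1}$, and we prove nothing. This exception includes the case in which both central characters are trivial. We also do not treat the problem in which one of the two representations is fixed.
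\item[(iii).] We have not optimized the exponent.
\end{enumerate}
\end{remark}

\subsection{Earlier Work}
For $\GL(2)\times\GL(1)$ and $\GL(2)\times\GL(2)$ the level aspect has a long history; see \cite{DFI02}, \cite{KMV02}, \cite{BH08}, \cite{MV10}, and \cite{HY26} for recent exponents. Jointly ramified pairs on $\GL(2)\times\GL(2)$ are treated by Hu, Michel and Nelson \cite{HMN22}. For $\GL(3)\times\GL(2)$, Kumar, Munshi and Singh \cite{KMS21} obtain subconvexity for two distinct prime levels in a certain relative range. Mitra \cite{Mit26} considers symmetric squares in the level aspect.

In arbitrary rank the archimedean aspect is due to Nelson \cite{Nel20}, \cite{Nel21}; see also \cite{Yan23b}. At finite places there are the results of Marshall \cite{Mar23} and of Hu and Nelson \cite{HN23}, \cite{HN25}, which concern prime power levels without conductor drop. Conductor dropping and odd conductor exponents are raised as open problems in \cite[\S1.4, \S1.6]{HN23}. Corollary \ref{B} has both features: the exponent is one, and the conductor is $q^{2n}$ rather than $q^{n(n+1)}$. We know of no earlier subconvex bound for the $L$-functions in Theorem \ref{A}, for any $n\geq2$.

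\subsection{Ideas of the Proof}
We regard the newform of $\pi$ as a form $\Phi$ for $\GL(n+1,\Z)$ with values in the functions on $(\Z/q\Z)^{n+1}$. The newform of $\pi'$ gives a weight with values in the same space, of the shape
\begin{equation}\label{shape}
(x,z)\longmapsto a(x)\chi(z),\qquad x\in(\Z/q\Z)^n,\quad z\in\Z/q\Z,\quad \chi=\omega\omega'.
\end{equation}
The period of $\Phi$ against this weight is essentially $q^{-n/2}L(1/2,\pi\times\pi')$. We truncate it to a nearly compact set by means of $L^2$-bounds along mirabolic subgroups. The truncated weight has compact support, so \eqref{rtf} needs no regularization and we do not rely on the results of \cite{Yan23a}.

We then amplify, in the tradition of \cite{DFI02} and \cite{IS95}. In place of Hecke operators we use $U_p$-type operators, for which the spherical vector is an approximate eigenvector in the Kirillov model. In this way the Hecke eigenvalues of $\pi'$ never reach the geometric side.

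For a rational matrix $\sigma$ which is not block diagonal, we must bound the correlation of a function \eqref{shape} with the $\sigma$-translate of another. The saving comes from the variable $z$, that is, from the center of $G'$. The central direction plays the same role in Nelson's volume bound \cite{Nel20}. Here it leads to a character sum of the kind found in Burgess's fourth moment \cite{Bur63}. There is no saving if $a$ or its Fourier transform concentrates on a rational hyperplane. We show by Rankin--Selberg theory that a cuspidal newform does not do so.

\subsection{Structure of This Paper}
The vectors are chosen in \S\ref{sec2}, where we also prove the mean value estimates. In \S\ref{sec3} we unfold, truncate and amplify the period. In \S\ref{sec4} we pass to the geometric side, which is estimated in \S\ref{sec5} and \S\ref{sec6}. The main results are deduced in \S\ref{sec7}.

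\subsection{Notation}
From now on $\pi$ and $\pi'$ are as in Theorem \ref{A}, and $\eps>0$ is small and fixed. Implied constants may depend on $n$, $T$ and $\eps$. We write $A\lle B$ if $A\ll q^{c\eps}B$ with $c$ depending only on $n$.

Let $\A$ be the adeles of $\Q$, and let $\psi$ be either of the two characters of $\Q\backslash\A$ with $\psi_\infty(t)=e^{\pm2\pi it}$. For $r\geq1$ put $G_r=\GL(r)$ and $\Gamma_r=G_r(\Z)$. We abbreviate $\Gamma=\Gamma_{n+1}$ and $\Gamma'=\Gamma_n$. Let $N_r$ be the upper unipotent subgroup, and let $P_r$ be the subgroup of matrices with last row $\eta=(0,\dots,0,1)$. For a column $x$ of length $r-1$ put $u(x)=\left(\begin{smallmatrix}I&x\\&1\end{smallmatrix}\right)$. On $P_r$ we use the measure $dp=dx\,dg$, where $p=u(x)\iota(g)$. Groups of $\Z_p$-points have volume one. Let $K_1(q)\subset G_r(\Zh)$ consist of the matrices whose last row is congruent to $\eta$ modulo $q$.

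For $g\in G_r(\R)$ put $g^1=|\det g|^{-1/r}g$, and let $G_r(\R)^1$ be the group of all $g^1$. We write $g^\vee$ for the inverse transpose. For a Whittaker function $W$ put $\widetilde W(g)=W(w_0g^\vee)$, with $w_0$ the antidiagonal permutation matrix.

Put $R_q=\Z/q\Z$. The restrictions of $\omega$ and $\omega'$ to $\Zh^\times$ are viewed as Dirichlet characters modulo $q$, and $\chi$ is their product. The symbol $\avg$ denotes an average over a finite set. Functions on $R_q^r$ carry the inner product $\langle F,F'\rangle=\avg F\overline{F'}$. The group $G(R_q)$ acts unitarily on functions of a column $\zeta\in R_q^{n+1}$ by $\rho(\sigma)F(\zeta)=F(\sigma^{-1}\zeta)$. Finally, $\mathbf e$ is the last standard basis column of length $n+1$.

\section{Choice of Local and Global Data}\label{sec2}

Write $L_p(s,\pi)=\prod_{i\leq n+1}(1-\alpha_{p,i}p^{-s})^{-1}$, with zero allowed among the $\alpha_{p,i}$, and define $\alpha'_p$ likewise. By \cite{LRS99} and \cite{MS04}, every local component of $\pi$ or $\pi'$ is induced from essentially square integrable representations whose exponents are at most
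$$
\vartheta=\tfrac12-\tfrac1{(n+1)^2+1}
$$
in absolute value. In particular $|\alpha_{p,i}|,|\alpha'_{p,j}|\leq p^{\vartheta}$. We also use Li's bound \cite{Li10}:
\begin{equation}\label{li}
L(1+\eps,\pi\times\widetilde\pi)\lle1,\qquad L(1+\eps,\pi'\times\widetilde\pi')\lle1.
\end{equation}

\subsection{The Ramified Factors}
\begin{lemma}\label{local}
Let $p^k\parallel q$ with $k\geq1$. Then $\pi_p\times\pi_p'$ has conductor exponent $2nk$, and
$$
L_p(s,\pi\times\pi')=\prod_{i,j}(1-\alpha_{p,i}\alpha'_{p,j}p^{-s})^{-1}.
$$
\end{lemma}
\begin{proof}
We use the local Langlands correspondence. Since $\omega_p\omega_p'$ has exponent $k$, we may label the two parameters $\varrho_1,\varrho_2$ so that $\det\varrho_1$ has exponent $k$. A ramified irreducible representation of the Weil group, of dimension $d$ and exponent $a$, has the single break $a/d-1$. So its determinant has exponent at most $a/d$. It follows that $\varrho_1=\mu\oplus\varrho_0$, with $\mu$ a character of exponent $k$ and $\varrho_0$ unramified.

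An irreducible Weil constituent of $\varrho_2$ is unramified, or has break less than $k-1$, or is a character $\mu'$ of exponent $k$. In the last case the rest of $\varrho_2$ is unramified, and so $\mu\mu'$ has exponent $k$ by hypothesis. Hence every constituent of $\mu\otimes\varrho_2$ is ramified with break $k-1$. Thus $\mu\otimes\varrho_2$ has trivial $L$-factor and exponent $k\dim\varrho_2$. The summand $\varrho_0\otimes\varrho_2$ has the stated $L$-factor and exponent $k(\dim\varrho_1-1)$.
\end{proof}

\subsection{Local Whittaker Functions}
For a Whittaker function $W$ on $G_r(\Q_p)$ and $s\geq0$ put
$$
\|W\|_s^2=\int_{N_{r-1}(\Q_p)\backslash G_{r-1}(\Q_p)}|W(\iota(g))|^2|\det g|^s\,dg.
$$
At the real place the definition is the same, except that we also average over the right translates of $W$ by $\mathrm O(r)$.

\subsubsection{Finite places}
Let $W_p$ be the essential vector \cite{JPSS81} in the $\psi$-Whittaker model of $\pi_p$, with $W_p(1)=1$. Let $W_p'$ be that of $\pi'_p$ with respect to $\psi^{-1}$. Put $p^\lambda=\diag(p^{\lambda_1},\dots,p^{\lambda_n})$. By Shintani's formula and its ramified version \cite{Mat13}, \cite{Miy14}, the value $W_p(\iota(p^\lambda))$ vanishes unless $\lambda_1\geq\dots\geq\lambda_n\geq0$, and then
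\begin{equation}\label{shintani}
W_p(\iota(p^\lambda))=\delta_B^{1/2}(\iota(p^\lambda))\,s_\lambda(\alpha_p).
\end{equation}
Here $s_\lambda$ is the Schur polynomial and $\delta_B$ is the modulus character of the Borel subgroup. The analogous formula holds for $W'_p$. Cauchy's identity and $\vartheta<1/2$ give
\begin{equation}\label{norm}
1\leq\|W_p\|_s^2=\sum_\lambda\frac{|s_\lambda(\alpha_p)|^2}{p^{(1+s)|\lambda|}}\leq\prod_{i,j}\Big(1-\frac{\alpha_{p,i}\overline{\alpha_{p,j}}}{p^{1+s}}\Big)^{-1}\ll1,
\end{equation}
and similarly for $W_p'$.

Let $p^k\parallel q$. We need three more facts.
\begin{enumerate}
\item[(a)] The norm $\|\cdot\|_0$ is invariant under $G_r(\Q_p)$, by Bernstein \cite{Ber84}.
\item[(b)] If $W$ is fixed by the principal congruence subgroup of level $p^k$, then $\|W\|_\eps^2\leq p^{kr^2\eps}\|W\|_0^2$. Indeed, on the support of $W$ all simple roots of the Iwasawa diagonal have absolute value at most $p^k$.
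\item[(c)] We have $\|\widetilde W'_p\|_0\ll1$. Indeed, the translate of $\widetilde W_p'$ by $\iota(p^{-k}I_{n-1})$ is fixed by $K_1(p^k)$, so it is a multiple of the essential vector of $\widetilde\pi'_p$. The local functional equation against a tempered unramified representation of $G_{n-1}(\Q_p)$ shows that the multiple has the modulus of a root number, which is one.
\end{enumerate}

\subsubsection{The real place}
For Whittaker functions $W_\infty$ of $\pi_\infty$ and $W'_\infty$ of $\pi'_\infty$, with respect to $\psi$ and $\psi^{-1}$, put
$$
Z_\infty(s)=\int_{N_n(\R)\backslash G'(\R)}W_\infty(\iota(h))W'_\infty(h)|\det h|^s\,dh.
$$
Define $\widetilde Z_\infty(s)$ in the same way from $\widetilde W_\infty$ and $\widetilde W'_\infty$.

\begin{lemma}\label{arch}
One can choose $W_\infty$ and $W'_\infty$ with the following properties.
\begin{enumerate}
\item The entire function $Z_\infty(s)/L_\infty(1/2+s,\pi\times\pi')$ has absolute value $\gg1$ at $s=0$.
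\item For $W\in\{W_\infty,W'_\infty,\widetilde W_\infty,\widetilde W'_\infty\}$ and $X$ in the universal enveloping algebra, $\|XW\|_\eps\ll_X1$.
\item On the line $\operatorname{Re}s=1/2+\eps$, both $Z_\infty(s)$ and $\widetilde Z_\infty(s)$ are $O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The pair $(\pi_\infty,\pi'_\infty)$ belongs to one of finitely many families of pairs of induced representations. Its continuous parameter $\nu$ lies in a compact set on which all exponents are at most $\vartheta$ in absolute value. On this set the representations are irreducible and generic. We use the Jacquet integrals of flat sections that are finite under the orthogonal group.

We recall the following from \cite{Jac09}, for the Rankin--Selberg integrals of type $(r,r-1)$ or $(r,r)$ formed from such sections. For large $\operatorname{Re}s$ they converge absolutely, locally uniformly in $\nu$. They continue meromorphically and are bounded at infinity in vertical strips. Their quotients by the $L$-factor are entire in $s$ and satisfy the local functional equation. By Stirling's formula and the Phragm\'en--Lindel\"of principle, these quotients are therefore locally bounded in $(s,\nu)$. By Vitali's theorem they are jointly continuous.

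For each $\nu$ there are sections for which the quotient in (1) is nonzero at $s=0$, by \cite{CPS04}. So (1) follows by compactness, with sections taken from a fixed finite set.

Each $XW$ is a linear combination of Jacquet integrals of finitely many flat sections, with coefficients polynomial in $\nu$. For such a Whittaker function $W$, of $\pi_\infty$ say, the integral of $|W(g)|^2e^{-\pi\|\eta g\|^2}|\det g|^{1+\eps}$ over $N_r(\R)\backslash G_r(\R)$ converges \cite{JS81}. It is a fixed multiple of $\|W\|_\eps^2$. By continuity it is $O(L_\infty(1+\eps,\pi\times\widetilde\pi))$, which is $O(1)$ because $\vartheta<1/2$. This proves (2).

For (3), the Cauchy--Schwarz inequality bounds $|Z_\infty(s)|^2$ by
$$
\int|W_\infty(\iota(h))|^2(1+\|\eta h\|^2)^{2n}|\det h|^\eps\,dh\int\frac{|W'_\infty(h)|^2|\det h|^{1+\eps}}{(1+\|\eta h\|^2)^{2n}}\,dh.
$$
The second integral is a fixed multiple of $\|W'_\infty\|_\eps^2$. Since $W_\infty(\iota(h)u(x))=\psi(\eta hx)W_\infty(\iota(h))$, multiplication by $(1+\|\eta h\|^2)^n$ is effected by a fixed $X$. The $\mathrm O(n+1)$-types of $XW_\infty$ lie in a fixed finite set, so the first integral is $\ll\|XW_\infty\|_\eps^2$. The same argument applies to $\widetilde Z_\infty$.
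\end{proof}

\subsection{Vector-valued Forms and the Automorphic Weight}
Let $\phi\in\pi$ and $\phi'\in\pi'$ be the cusp forms with Whittaker functions $\prod_vW_v$ and $\prod_vW_v'$. Both are fixed by $K_1(q)$. Let $a_q$ be the matrix $\iota(qI_n)$, regarded in $G(\A_\fin)$. Conjugation by $a_q$ takes $K_1(q)$ to the stabilizer in $G(\Zh)$ of $\mathbf e$ modulo $q$. We may therefore define, for a primitive column $\zeta\in R_q^{n+1}$ and a primitive row $\xi\in R_q^n$,
\begin{align*}
\phi_\zeta&=\pi(\kappa a_q)\phi,&&\text{where }\kappa\in G(\Zh),\ \kappa\mathbf e\equiv\zeta,\\
\phi'_\xi&=\pi'(\kappa)\phi',&&\text{where }\kappa\in G'(\Zh),\ \eta\kappa^{-1}\equiv\xi.
\end{align*}
For imprimitive indices these forms are defined to be zero. For a column $x\in R_q^n$ put
\begin{equation}\label{Psi}
\Psi_x=q^{-n/2}\sum_\xi\psi_\fin(-\xi x/q)\,\phi'_\xi.
\end{equation}
For $\kappa$ in $G(\Zh)$ or $G'(\Zh)$, as appropriate, we have
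$$
\pi(\kappa)\phi_\zeta=\phi_{\kappa\zeta},\qquad\pi'(\kappa)\phi'_\xi=\phi'_{\xi\kappa^{-1}},\qquad\pi'(\kappa)\Psi_x=\Psi_{\kappa x}.
$$
In particular $\phi_{t\zeta}=\omega(t)\phi_\zeta$ and $\Psi_{tx}=\omega'(t)\Psi_x$ for $t\in R_q^\times$.

Let $\Phi(g)$ be the function $\zeta\mapsto\phi_\zeta(g)$, and let $\Psi(h)$ be the function $x\mapsto\Psi_x(h)$. Then
\begin{equation}\label{aut}
\Phi(\gamma g)=\rho(\gamma)\Phi(g),\qquad\gamma\in\Gamma,\ g\in G(\R).
\end{equation}
Our automorphic weight $v(h)$ is the function on $R_q^{n+1}$ given by
\begin{equation}\label{weight}
v(h)(x,z)=\overline{\Psi_x(h)}\,\chi(z),\qquad x\in R_q^n,\ z\in R_q.
\end{equation}
Note that $\|v(h)\|\leq\|\Psi(h)\|$.

For a cusp form $\varphi$ on $G_r(\A)$ put
$$
\CN(\varphi)=\int_{\mathrm O(r)}\int_{P_r(\Q)\backslash P_r(\A)}|\varphi(p\kappa)|^2|\det p|^\eps\,dp\,d\kappa.
$$
If the Whittaker function of $\varphi$ factors, then Parseval's identity shows that $\CN(\varphi)$ is the product of the squares of its local norms $\|\cdot\|_\eps$.

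\begin{lemma}\label{norms}
Let $\widetilde\phi'_\xi(h)=\phi'_\xi(h^\vee)$. For every fixed $X$ in the universal enveloping algebra,
$$
\CN(X\phi_\zeta)\lle1,\qquad\CN(\widetilde\phi'_\xi)\lle1,\qquad\CN(\Psi_x)\lle1.
$$
\end{lemma}
\begin{proof}
The real place is covered by Lemma \ref{arch}, and the primes $p\nmid q$ by \eqref{norm} and \eqref{li}. At the primes dividing $q$, the first two bounds follow from \eqref{norm} and (a)--(c).

Suppose that $x\equiv0\pmod p$ for some $p\mid q$. Then the character in \eqref{Psi} depends only on $\xi$ modulo $q/p$. The sum of the $\phi'_\xi$ over such a residue class is zero or is fixed by a conjugate of $K_1(q/p)$. Since $\pi'$ has conductor $q$, it vanishes, and so $\Psi_x=0$.

The primitive $x$ form one orbit under $G'(\Zh)$, and they are as numerous as the primitive $\xi$. By (a) and Parseval's identity on $R_q^n$, the components of $\Psi_x$ and $\phi'$ in $\bigotimes_{p\mid q}\pi'_p$ therefore have the same norm $\|\cdot\|_0$. Now apply (b).
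\end{proof}

\subsection{Mean Value Estimates}
Let $(\varphi_x)_{x\in S}$ be a finite family of cusp forms on $G_r(\A)$ that is permuted by $P_r(\Zh)$. Since $P_r(\A)=P_r(\Q)P_r(\R)P_r(\Zh)$,
\begin{equation}\label{horo}
\int_{\mathrm O(r)}\int_{P_r(\Z)\backslash P_r(\R)}\sum_{x\in S}|\varphi_x(p\kappa)|^2|\det p|^\eps\,dp\,d\kappa=\sum_{x\in S}\CN(\varphi_x).
\end{equation}
Suppose moreover that $S$ lies in a larger family permuted by $G_r(\Zh)$. Unfolding, and using the Iwasawa decomposition, we see that \eqref{horo} is a fixed multiple of
\begin{equation}\label{eis}
\int_{\Gamma_r\backslash G_r(\R)^1}\ \sum_{\gamma\in P_r(\Z)\backslash\Gamma_r}\|\eta\gamma g\|^{-r(1+\eps)}\sum_{x\in\gamma^{-1}S}|\varphi_x(g)|^2\,dg.
\end{equation}
Here $\eta\gamma$ runs over the primitive integral rows. By Minkowski's theorem, $\sum_\gamma\|\eta\gamma g\|^{-r(1+\eps)}\gg1$. Hence Lemma \ref{norms} gives, for fixed $X$,
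\begin{equation}\label{L2}
\int_{\Gamma\backslash G(\R)^1}\|X\Phi(g)\|^2\,dg\lle1.
\end{equation}

The next lemma says that neither $\Psi$ nor its Fourier transform concentrates on a rational hyperplane. For $h\in G'(\R)$ put
\begin{align*}
E(h)&=\sum_{\mathbf a}\|\mathbf ah^1\|^{-n(1+\eps)}\avg_x\,(\mathbf ax,q)\,|\Psi_x(h)|^2,\\
E^*(h)&=\sum_{\mathbf z}\|(h^1)^{-1}\mathbf z\|^{-n(1+\eps)}\avg_\xi\,(\xi\mathbf z,q)\,|\phi'_\xi(h)|^2.
\end{align*}
Here $\mathbf a$ and $\mathbf z$ run over the primitive integral rows and columns of length $n$, and $(\cdot,\cdot)$ is the greatest common divisor. Both functions are invariant under $\Gamma'$ and under positive scalars. By Minkowski's theorem again, $\|\Psi(h)\|^2\ll E(h)$.

\begin{lemma}\label{nonconc}
We have $\int_{\Gamma'\backslash G'(\R)^1}(E(h)+E^*(h))\,dh\lle1$.
\end{lemma}
\begin{proof}
For $d\mid q$ let $S_d=\{x\in R_q^n:\ d\mid\eta x\}$. This set is stable under $P_n(\Zh)$ and has $q^n/d$ elements, and $\gamma^{-1}S_d=\{x:\ d\mid\eta\gamma x\}$. Bound $(\mathbf ax,q)$ by the sum of the common divisors $d$ of $\mathbf ax$ and $q$. By \eqref{eis} and Lemma \ref{norms}, each $d$ contributes $\lle1$ to the integral of $E$. For $E^*$, substitute $h\mapsto h^\vee$ and apply the same argument to the forms $\widetilde\phi'_\xi$, indexed by the transposes of the $\xi$.
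\end{proof}

Fix a compact symmetric neighborhood $\CU$ of the identity in $G(\R)^1$ in which every matrix has lower right entry in $[1/2,2]$. By the parametrix construction \cite[Lemma 4.1]{Art78}, there are $X_1,X_2$ in the universal enveloping algebra and $f_1,f_2\in C_c(G(\R)^1)$ such that
\begin{equation}\label{param}
F(g)=\sum_{i=1}^2\int_{G(\R)^1}(X_iF)(gg')f_i(g')\,dg'
\end{equation}
for every smooth $F$. The supports can be taken so small that $g'g''^{-1}\in\CU$ for $g',g''\in\operatorname{supp}f_i$.

For $h\in G'(\R)$ let $\mu_1(h)\leq\dots\leq\mu_n(h)$ be the successive minima of the lattice of rows $\Z^nh$. Let $\mathcal X$ be the part of $\Gamma'\backslash G'(\R)$ where $1/2\leq|\det h|\leq2q$.

\begin{lemma}\label{restrict}
Let $\varphi_\zeta\in\pi$, $\zeta\in R_q^{n+1}$, satisfy $\pi(\kappa)\varphi_\zeta=\varphi_{\kappa\zeta}$ for $\kappa\in P_{n+1}(\Zh)$. Suppose that $\CN(X_i\varphi_\zeta)\leq B^2$ for all $i$ and $\zeta$. Let $F(g)$ be the function $\zeta\mapsto\varphi_\zeta(g)$. Then, for $Y\geq1$,
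$$
\int_{\mathcal X}|\langle F(\iota(h)),v(h)\rangle|\,dh\lle B,\qquad\int_{\substack{h\in\mathcal X\\ \mu_1(h)<1/Y}}|\langle F(\iota(h)),v(h)\rangle|\,dh\lle BY^{-1/2}.
$$
\end{lemma}
\begin{proof}
Put $\Theta(h)=\prod_i\max(1,\mu_i(h)^{-1})$. By \eqref{param} and the Iwasawa decomposition,
$$
\|F(\iota(h))\|^2\ll\sum_i\int_{\mathrm O(n+1)}\int_{h_1}\int_{\|x\|\ll1}\|X_iF(u(hx)\iota(hh_1)\kappa)\|^2\,dx\,dh_1\,d\kappa,
$$
with $h_1$ in a fixed compact subset of $G'(\R)$. The integrand is $\Z^n$-periodic in $hx$. The lattice $h^{-1}\Z^n$ is dual to $\Z^nh$. So, by transference, a ball of bounded radius contains $\ll\prod_i\max(1,\mu_i(h))\asymp|\det h|\Theta(h)$ of its points. The $x$-integral is therefore $\ll\Theta(h)$ times the integral over $hx\in\R^n/\Z^n$. Integrating over $h$ and using \eqref{horo}, we get
\begin{equation}\label{r1}
\int_{\mathcal X}\|F(\iota(h))\|^2\,\Theta(h)^{-1}\,dh\ll B^2.
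\end{equation}

On $\mathcal X$ we have $\mu_n(h)\gg1$. If $\mu_1(h)<1/Y$, it follows that
\begin{align*}
\Theta(h)&\ll Y^{n-1}\prod_i\max\big(1,(Y\mu_i(h))^{-1}\big)\ll Y^{n-1}\,\#\{0\neq\mathbf a\in\Z^n:\ \|\mathbf ah\|\leq1/Y\}\\
&\ll Y^{-1}\sum_{\mathbf a\text{ primitive}}\|\mathbf ah^1\|^{-n(1+\eps)}.
\end{align*}
So $\Theta(h)\|v(h)\|^2\ll Y^{-1}E(h)$ for such $h$. Taking $Y=1$, and noting that $\Theta(h)=1$ when $\mu_1(h)\geq1$, we also get $\Theta(h)\|v(h)\|^2\ll E(h)$ on all of $\mathcal X$. Both claims now follow from \eqref{r1}, Lemma \ref{nonconc} and the Cauchy--Schwarz inequality.
\end{proof}

\section{The Spectral Side}\label{sec3}

\subsection{Unfolding}
Put
$$
I(s)=\int_{\Gamma'\backslash G'(\R)}\langle\Phi(\iota(h)),v(h)\rangle|\det h|^s\,dh.
$$
By rapid decay this converges absolutely for every $s$. The test vector that appears below is a unipotent average of a newvector, as in \cite{BKL19}.

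\begin{prop}\label{unfold}
There is a constant $c_0$ of modulus $|R_q^\times|/q$ such that
$$
I(s)=c_0\,q^{ns-n/2}Z_\infty(s)L(1/2+s,\pi\times\pi').
$$
\end{prop}
\begin{proof}
The integrand, as a function on $[G']=G'(\Q)\backslash G'(\A)$, is right invariant under $G'(\Zh)$. So we may integrate over $[G']$. For $z\in R_q^\times$ we have $\phi_{(zx,z)}\Psi_{zx}\overline\chi(z)=\phi_{(x,1)}\Psi_x$. Also $\phi_{(x,1)}=\pi(a_qu(x/q))\phi$, with $u(x/q)$ regarded in $G(\A_\fin)$. Therefore
$$
\langle\Phi(\iota(h)),v(h)\rangle=\frac{|R_q^\times|}{q}\,q^{-n/2}\sum_\xi\phi'_\xi(h)\,\phi^{[\xi]}(\iota(h)a_q),
$$
where $\phi^{[\xi]}(g)=\avg_x\psi_\fin(-\xi x/q)\phi(gu(x/q))$.

Translating $h$ by $G'(\Zh)$ shows that every primitive $\xi$ contributes as much as $\xi=\eta$. The number of these $\xi$ is $[G'(\Zh):K_1(q)]$. Removing $a_q$ by a central translation of $h$ produces $q^{ns}$ times a constant of modulus one.

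The Whittaker function of $\phi$ vanishes at $\iota(h)$ unless $\eta h_\fin$ is integral. Hence the Whittaker function of $\phi^{[\eta]}$ at $\iota(h)$ is that of $\phi$, multiplied by the indicator of $\eta h_\fin\equiv\eta\pmod q$. For large $\operatorname{Re}s$ the integral now unfolds into local integrals \cite{JPSS83}. These are $Z_\infty(s)$ at the real place and $L_p(1/2+s,\pi\times\pi')$ at $p\nmid q$.

Let $p^k\parallel q$, and write $h=p^\lambda\kappa$ modulo $N_n(\Q_p)$, with $\kappa\in G'(\Z_p)$. The congruence says that $\lambda_n=0$ and $\kappa\in K_1(p^k)$. By \eqref{shintani} the local integral is
$$
[G'(\Z_p):K_1(p^k)]^{-1}\sum_{\lambda_1\geq\dots\geq\lambda_n=0}s_\lambda(\alpha_p)s_\lambda(\alpha'_p)\,p^{-(1/2+s)|\lambda|}.
$$
At most $n-1$ of the $\alpha'_{p,j}$ are nonzero, because $\pi'_p$ is ramified. So the condition $\lambda_n=0$ can be dropped. By Cauchy's identity and Lemma \ref{local} the sum is $L_p(1/2+s,\pi\times\pi')$. The indices cancel, and the proposition follows.
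\end{proof}

\subsection{Truncation}
Let $Y$ be a parameter with $q^c\leq Y\leq q^{1/2}$, for some $c>0$ depending only on $n$. We may assume that $q$ is large. Fix a smooth function $w:\R_{>0}\to[0,1]$ that vanishes on $(0,1/2]$ and satisfies $w(y)+w(1/y)=1$. Let $\fF$ be a fundamental domain for $\Gamma'$ in
$$
\{h\in G'(\R):\ 1/2\leq|\det h|\leq2Y,\ \mu_1(h)\geq1/Y\}.
$$
Its volume is $O(\log Y)$. Define the truncated period by
$$
\CP(F)=\int_\fF\langle F(\iota(h)),v(h)\rangle\big(w(|\det h|)-w(|\det h|/Y)\big)\,dh.
$$

The dual data $(\widetilde\pi,\widetilde\pi',\widetilde W_\infty,\widetilde W'_\infty,\psi^{-1})$ satisfy the hypotheses of Theorem \ref{A} and parts (2) and (3) of Lemma \ref{arch}. So our constructions and upper bounds apply to them as well. We mark the resulting objects with a dagger.

\begin{prop}\label{trunc}
We have
$$
L(1/2,\pi\times\pi')\lle q^{n/2}\big(|\CP(\Phi)|+|\CP^\dagger(\Phi^\dagger)|+Y^{-1/2}\big).
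$$
\end{prop}
\begin{proof}
The reciprocal of $L_\infty(1/2,\pi\times\pi')$ is bounded. So Lemma \ref{arch}(1) and Proposition \ref{unfold} give $L(1/2,\pi\times\pi')\lle q^{n/2}|I(0)|$.

Since the conductor is $q^{2n}$, the global and archimedean functional equations give $I(-s)=c_1I^\dagger(s)$ with $|c_1|=1$. For $D\geq1$, let $I_D$ be the integral $I(0)$ with the factor $w(|\det h|/D)$ inserted. By Mellin inversion,
$$
I_D=\frac1{2\pi i}\int_{(1/2+\eps)}I(s)D^{-s}\widehat w(s)\,ds,\qquad\widehat w(s)=\int_0^\infty w(y)y^{-s}\frac{dy}y.
$$
Inserting $w(|\det h|^{-1})$ instead gives the same formula with $D=1$ and with $I(-s)$ in place of $I(s)$. Hence $I(0)=I_1+c_1I_1^\dagger$.

On the line of integration $L(1/2+s,\pi\times\pi')\lle1$, by \eqref{li}, \eqref{norm} and the Cauchy--Schwarz inequality. So $I(s)\lle1$ there, by Lemma \ref{arch}(3), and $I_Y\lle Y^{-1/2}$. Finally, Lemmas \ref{norms} and \ref{restrict} give $I_1-I_Y-\CP(\Phi)\lle Y^{-1/2}$. The same estimates hold for the dual data.
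\end{proof}

Lemma \ref{restrict} gives $\CP(\Phi)\lle1$, which recovers the convexity bound. It remains to save a power of $q$.

\subsection{Amplification}
Let $\ell\nmid q$ be a prime and let $m=\ell^j$. For a column $y\in\Z^n$ put
$$
\delta_{m,y}=\begin{pmatrix}I_n&y\\&m\end{pmatrix},\qquad U_m=m^{-n/2}\sum_{y\bmod m}\pi_\ell(\delta_{m,y}^{-1}).
$$
We apply $U_m$ only to vectors that are spherical at $\ell$. The cosets $\delta_{m,y}^{-1}G(\Z_\ell)$ are permuted by $P_{n+1}(\Z_\ell)$, so the family $(U_m\phi_\zeta)$ is permuted by $P_{n+1}(\Zh)$. Left invariance under $G(\Q)$ gives
\begin{equation}\label{classical}
(U_m\Phi)(g)=m^{-n/2}\sum_{y\bmod m}\rho(\delta_{m,y})^{-1}\Phi(\delta_{m,y}g),\qquad g\in G(\R).
\end{equation}

\begin{lemma}\label{amp}
For each prime $\ell\nmid q$ there are $j\in\{1,\dots,n+1\}$ and a number $b$ with $|b|\gg1$ such that $\|U_{\ell^j}W_\ell-bW_\ell\|_\eps\ll\ell^{-1/2}$.
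\end{lemma}
\begin{proof}
Write $\alpha=\alpha_\ell$. Let $b_j$ be the complete symmetric polynomial of degree $j$ in the $\alpha_i^{-1}$. The product of the $\alpha_i^{-1}$ has modulus one, and it is a polynomial in $b_1,\dots,b_{n+1}$ without constant term. Hence $\max_{1\leq j\leq n+1}|b_j|\geq c_2$ for some $c_2\in(0,1]$ depending only on $n$; compare \cite{BM15}. Let $j\geq1$ be least with $|b_j|\geq c_2$, and put $b=b_j$.

Consider functions $F$ on partitions $\lambda$ with at most $n$ parts, normed by $\|F\|^2=\sum_\lambda|F(\lambda)|^2\ell^{-|\lambda|}$. Put $F_0(\lambda)=s_\lambda(\alpha)$, so that $\|F_0\|\ll1$ by \eqref{norm}. Define
$$
(UF)(\lambda)=\omega_\ell(\ell)^{-1}F(\lambda+(1,\dots,1)),\qquad(H_iF)(\lambda)=\sum_\nu F(\nu),
$$
where $\nu$ runs over the partitions for which $\lambda/\nu$ is a horizontal strip of size $i$. The operator $H_i$ has norm $\ll_i\ell^{-i/2}$.

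We have $\delta_{m,y}^{-1}=m^{-1}u(-y)\iota(mI_n)$. So \eqref{shintani} shows that $(U_{\ell^j}W_\ell)(\iota(\ell^\lambda))$ vanishes unless $\lambda$ is a partition, and then equals $\delta_B^{1/2}(\iota(\ell^\lambda))(U^jF_0)(\lambda)$. It is therefore enough to prove $\|U^jF_0-b_jF_0\|\ll\ell^{-1/2}$.

By Pieri's rule for the dual of a symmetric power, $b_ks_\lambda(\alpha)=\sum_\nu s_\nu(\alpha)$. Here $\nu\in\Z^{n+1}$ runs over the weights with
$$
\lambda_1\geq\nu_1\geq\lambda_2\geq\dots\geq\lambda_n\geq\nu_n\geq0\geq\nu_{n+1},\qquad\textstyle\sum_i\nu_i=|\lambda|-k.
$$
Grouping the terms with $\nu_{n+1}=i-k$, and using $\prod_i\alpha_i=\omega_\ell(\ell)$, we obtain
$$
b_kF_0=U^kF_0+\sum_{i=1}^kH_iU^{k-i}F_0.
$$
Since $|b_k|\leq1$ for $k<j$, induction gives $\|U^kF_0\|\ll1$ for these $k$. The case $k=j$ is then the desired bound.
\end{proof}

Only $O(1)$ primes in $[Y,2Y]$ divide $q$. So there is one $j\leq n+1$ that occurs in Lemma \ref{amp} for $\gg Y/\log Y$ primes $\ell\in[Y,2Y]$. Let $\CM$ be the set of the corresponding $\ell^j$, and put $M=(2Y)^{n+1}$. Thus
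\begin{equation}\label{M}
Y/\log Y\ll|\CM|\leq Y,\qquad Y\leq m\leq M,\qquad m\asymp m'\qquad(m,m'\in\CM).
\end{equation}

\begin{prop}\label{ampl}
There are numbers $c_m\ll1$ such that
$$
\CP(\Phi)-\frac1{|\CM|}\sum_{m\in\CM}c_m\CP(U_m\Phi)\lle Y^{-1/2}.
$$
\end{prop}
\begin{proof}
Passing from $X_i\phi_\zeta$ to $(U_m-b)X_i\phi_\zeta$ changes only the local factor of $\CN$ at $\ell$. So $\CN((U_m-b)X_i\phi_\zeta)\lle Y^{-1}$, by Lemmas \ref{norms} and \ref{amp}. Lemma \ref{restrict} now gives $\CP(U_m\Phi)-b\CP(\Phi)\lle Y^{-1/2}$. Take $c_m=b^{-1}$ and average over $m$.
\end{proof}

\section{The Amplified Relative Trace Formula}\label{sec4}

\subsection{The Geometric Side}
Let $\sigma\in G(\Q)$ be invertible modulo $q$. We say that $\sigma$ is \textit{relevant} for $(h,h')\in\fF\times\fF$ if
\begin{equation}\label{rel}
\big(\iota(h)^{-1}\sigma\iota(h')\big)^1\in\CU.
\end{equation}
Let $\mathcal O(\sigma)$ be the integral of $|\langle\rho(\sigma)v(h'),v(h)\rangle|$ over the pairs $(h,h')$ for which $\sigma$ is relevant. Put
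$$
J=\sum_{m,m'\in\CM}(mm')^{-n/2}\sum_{y\bmod m}\ \sum_{y'\bmod m'}\ \sum_{\sigma\in\delta_{m,y}^{-1}\Gamma\delta_{m',y'}}\mathcal O(\sigma).
$$
The following inequality is the form of \eqref{rtf} that we need. The Cauchy--Schwarz inequality takes the place of positivity of the spectral side.

\begin{prop}\label{pretrace}
We have $\big|\sum_mc_m\CP(U_m\Phi)\big|^2\lle J$.
\end{prop}
\begin{proof}
Write $\delta=\delta_{m,y}$ and $a=(\delta\iota(h))^1$. Positive scalars act on $\Phi$ by a unitary character. So \eqref{classical} gives
$$
\sum_mc_m\CP(U_m\Phi)=\sum_{m,y}m^{-n/2}\int_\fF c(m,h)\,\langle\Phi(a),\rho(\delta)v(h)\rangle\,dh
$$
with $c(m,h)\ll1$. Insert \eqref{param} and fold the integral using \eqref{aut}. The right side becomes $\sum_i\int_{\Gamma\backslash G(\R)^1}\langle X_i\Phi(g),Q_i(g)\rangle\,dg$, where
$$
Q_i(g)=\sum_{m,y}m^{-n/2}\int_\fF\sum_{\gamma\in\Gamma}\overline{c(m,h)f_i(a^{-1}\gamma g)}\,\rho(\gamma^{-1}\delta)v(h)\,dh.
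$$
By \eqref{L2} it suffices to show that $\int\|Q_i(g)\|^2dg\ll J$.

Expand the square, marking the second set of variables with primes, and unfold one of the sums over $\Gamma$. The term indexed by the remaining $\gamma$ contains the factors
$$
\int_{G(\R)^1}\overline{f_i(a^{-1}\gamma g)}f_i(a'^{-1}g)\,dg\qquad\text{and}\qquad\langle v(h),\rho(\delta^{-1}\gamma\delta')v(h')\rangle.
$$
The first is bounded, and it vanishes unless $a^{-1}\gamma a'\in\CU$. This condition is \eqref{rel} for $\sigma=\delta^{-1}\gamma\delta'$.
\end{proof}

Write
$$
\sigma=\begin{pmatrix}A&\mathbf b\\ \mathbf c&\beta\end{pmatrix},
$$
with $A$ of size $n$, and let $\beta'$ be the lower right entry of $\sigma^{-1}$. We decompose
$$
J=J_{\mathrm{Diag}}+J_{\mathrm{Small}}+J_{\mathrm{Big}}.
$$
The three parts consist of the terms with $\mathbf b=0$ and $\mathbf c=0$, with $\mathbf b\neq0$ and $\mathbf c=0$, and with $\mathbf c\neq0$. The first two make up the small Bruhat cell for the parabolic subgroup of type $(n,1)$.

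For the $\sigma$ occurring in $J$, the matrices $m\sigma$ and $m'\sigma^{-1}$ are integral. Suppose that $\sigma$ is relevant for $(h,h')$. Define $\tau>0$ by $\tau^{n+1}=(m'/m)|\det h'/\det h|$. Then \eqref{rel} and \eqref{M} give
\begin{equation}\label{sizes}
\beta\asymp\tau,\quad\beta'\asymp\tau^{-1},\quad\|h^{-1}\mathbf b\|\ll\tau,\quad\|\mathbf ch'\|\ll\tau,\quad\tau^{n+1}\asymp\frac{|\det h'|}{|\det h|}.
\end{equation}
In particular $\beta$ and $\beta'$ are positive.

\subsection{Counting Rational Points}
\begin{lemma}\label{count}
Let $h,h'\in\fF$ and $m,m'\in\CM$. The number of triples $(y,y',\sigma)$ in $J$ for which $\sigma$ is relevant for $(h,h')$ is $\ll(mm')^nY^{n(n+2)}$.
\end{lemma}
\begin{proof}
There are $m^n$ choices of $y$. The cosets $\Gamma\delta_{m',y'}$ are distinct, so $y$ and $\sigma$ determine $y'$. All $\delta_{m',y'}$ lie in one double coset of $\Gamma$, which has degree $|\mathbb P^n(\Z/m'\Z)|\ll m'^n$. So for given $y$ there are $\ll m'^n$ possible cosets $\sigma\Gamma$.

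Suppose that $\sigma$ and $\sigma\gamma$ are both relevant, with $\gamma\in\Gamma$. Then $\iota(h')^{-1}\gamma\iota(h')$ is a bounded matrix that preserves the lattice $\Z^nh'\oplus\Z$. The successive minima $\mu_1,\dots,\mu_{n+1}$ of this lattice are at least $1/Y$, and their product is $O(Y)$. The matrix is determined by the images of independent vectors realizing the minima. The $j$-th image has $\ll\prod_i\max(1,\mu_j/\mu_i)\leq(Y\mu_j)^n$ possible values. Hence there are $\ll Y^{n(n+2)}$ choices of $\gamma$.
\end{proof}

\section{Orbital Integrals on the Small Cell}\label{sec5}

\begin{prop}\label{diag}
We have $J_{\mathrm{Diag}}\lle|\CM|$.
\end{prop}
\begin{proof}
For $\sigma=\diag(A,\beta)$ we compute
$$
\delta_{m,y}\,\sigma\,\delta_{m',y'}^{-1}=\begin{pmatrix}A&(\beta y-Ay')/m'\\&\beta m/m'\end{pmatrix}.
$$
As $\beta>0$, this lies in $\Gamma$ exactly when $A\in\Gamma'$, $\beta=m'/m$ and $y/m\equiv Ay'/m'\pmod{\Z^n}$. For given $A$ the congruence has $m^n$ solutions $(y,y')$ if $m=m'$. Otherwise $m$ and $m'$ are coprime, and it has one solution.

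Here $\tau\asymp1$, so \eqref{rel} confines $h^{-1}Ah'$ to a fixed compact set $\mathcal K\subset G'(\R)$. Hence
$$
J_{\mathrm{Diag}}\ll\big(|\CM|+|\CM|^2Y^{-n}\big)\int_\fF\int_\fF\sum_{A\in\Gamma'}\mathbf 1_{\mathcal K}(h^{-1}Ah')\big(\|\Psi(h)\|^2+\|\Psi(h')\|^2\big)\,dh\,dh'.
$$
In each of the two terms, unfold the sum over $A$ against the variable that does not occur in $\Psi$. The double integral is then $\ll\int_\fF\|\Psi(h)\|^2dh$, which is $\lle1$ by Lemma \ref{nonconc}.
\end{proof}

\begin{prop}\label{small}
We have $J_{\mathrm{Small}}\lle|\CM|^2M^{3n/2}Y^{n(n+2)}q^{-1/4}$.
\end{prop}
\begin{proof}
Let $\sigma$ be relevant for $(h,h')$, with $\mathbf c=0$ and $\mathbf b\neq0$. Then $A$ and $\beta$ are invertible modulo $q$. By \eqref{weight},
$$
\langle\rho(\sigma)v(h'),v(h)\rangle=\overline\chi(\beta)\avg_x\overline{\Psi_x(h')}\cdot\frac1q\sum_{z\in R_q^\times}\Psi_{Ax+\mathbf bz}(h).
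$$
By \eqref{Psi}, the sum over $z$ multiplies the Fourier coefficient $\phi'_\xi(h)$ by a Ramanujan sum, of modulus at most $(\xi\mathbf b,q)$. The Cauchy--Schwarz inequality and Parseval's identity give
$$
|\langle\rho(\sigma)v(h'),v(h)\rangle|^2\leq q^{-1}\|\Psi(h')\|^2\avg_\xi\,(\xi\mathbf b,q)\,|\phi'_\xi(h)|^2.
$$

Write $m\mathbf b=d\mathbf z$, with $d\geq1$ an integer and $\mathbf z$ primitive. Then $(\xi\mathbf b,q)\leq d\,(\xi\mathbf z,q)$, and \eqref{sizes} gives $\|(h^1)^{-1}\mathbf z\|\ll|\det h|^{1/n}M\tau/d$. So the last average is at most
$$
d\,\|(h^1)^{-1}\mathbf z\|^{n(1+\eps)}E^*(h)\lle M^n\tau^n|\det h|\,E^*(h)\ll M^nYE^*(h).
$$
Since $Y\leq q^{1/2}$, we obtain
$$
\langle\rho(\sigma)v(h'),v(h)\rangle\lle M^{n/2}q^{-1/4}\big(E^*(h)E(h')\big)^{1/2}.
$$
This bound does not depend on $\sigma$. Sum it using Lemma \ref{count}, and integrate using Lemma \ref{nonconc}.
\end{proof}

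\section{Orbital Integrals on the Big Cell}\label{sec6}

\subsection{A Character Sum}
For $\beta,\beta',y,t\in R_q$ put
$$
S(y,t)=\avg_{z\in R_q}\chi(z)\,\overline\chi(y+\beta z)\,\overline\chi(z+\beta't)\,\chi(y+\beta z+t).
$$

\begin{lemma}\label{char}
We have $\avg_t|S(y,t)|\lle(\beta'y,q_*)^{1/2}q_*^{-1/2}$.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem it suffices to prove this for $q=p^k$, with $\lle$ replaced by $\leq5\,\cdot$.

Let $k=1$. We may assume that $p\nmid\beta'y$. Note that $p$ is odd, since $\chi$ is primitive. The summand is $\chi(Q(z))$, where
$$
Q(z)=z(y+\beta z+t)\big((y+\beta z)(z+\beta't)\big)^{p-2}.
$$
If $t\notin\{0,-y\}$, then $Q$ has at most four distinct roots, and $z=0$ is a simple root. Weil's bound gives $|S(y,t)|\leq3p^{-1/2}$. Hence $\avg_t|S(y,t)|\leq3p^{-1/2}+2/p$.

Let $k\geq2$, and put $j=\lfloor k/2\rfloor$. The map $z_1\mapsto\chi(1+p^{k-j}z_1)$ is a primitive additive character modulo $p^j$. Replace $z$ by $z+p^{k-j}z_1$ and average over $z_1$. Only those $z$ survive for which the four linear forms are units and
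$$
\frac1z-\frac\beta{y+\beta z}-\frac1{z+\beta't}+\frac\beta{y+\beta z+t}\equiv0\pmod{p^j}.
$$
After clearing denominators this reads
\begin{equation}\label{quad}
t\,\big(\beta'yt+\beta'(y+\beta z)^2-\beta z^2\big)\equiv0\pmod{p^j}.
\end{equation}
So $\avg_t|S(y,t)|$ is at most the proportion of pairs $(z,t)$ satisfying \eqref{quad}.

Fix $z$, and write $(\beta'y,p^j)=p^i$. If $i=j$ there is nothing to prove. Otherwise \eqref{quad} implies that $t$ has valuation at least $(j-i)/2$, or that the second factor has valuation at least $(j+i)/2$. Each alternative holds for a proportion at most $p^{-(j-i)/2}$ of the $t$.
\end{proof}

\subsection{A Bilinear Estimate}
\begin{lemma}\label{bilinear}
Let $a$ and $a'$ be functions on $R_q^n$. Put $v(x,z)=a(x)\chi(z)$ and $v'(x,z)=a'(x)\chi(z)$. Then, for every $\sigma\in G(R_q)$,
$$
|\langle\rho(\sigma)v',v\rangle|^2\lle q_*^{-1/2}\|a\|^2\avg_x\,(\beta'\mathbf cx,q_*)^{1/2}|a'(x)|^2.
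$$
\end{lemma}
\begin{proof}
View $a$ and $a'$ as functions of $\zeta=(x,z)$ that do not depend on $z$. Put $K(\zeta)=\chi(z)\overline\chi(\mathbf cx+\beta z)$. Then
$$
\langle\rho(\sigma)v',v\rangle=\avg_\zeta\overline{a(\sigma\zeta)}\,a'(\zeta)K(\zeta).
$$
Let $\mathbf e'=\sigma^{-1}\mathbf e$. The factor $a(\sigma\zeta)$ is invariant under $\zeta\mapsto\zeta+t\mathbf e'$. Average over $t\in R_q$, and remove this factor by the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{cs}
|\langle\rho(\sigma)v',v\rangle|^2\leq\|a\|^2\avg_{\zeta,t}a'(\zeta)\overline{a'(\zeta+t\mathbf e')}\,K(\zeta)\overline{K(\zeta+t\mathbf e')}.
\end{equation}

The shift by $t\mathbf e'$ adds $\beta't$ to $z$ and adds $t$ to $\mathbf cx+\beta z$. Neither value of $a'$ in \eqref{cs} depends on $z$. The average over $z$ of the product of the two values of $K$ is $S(\mathbf cx,t)$. This average is replaced by its complex conjugate under $(\zeta,t)\mapsto(\zeta+t\mathbf e',-t)$. So the inequality between the arithmetic and geometric means bounds \eqref{cs} by
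$$
\|a\|^2\avg_x|a'(x)|^2\avg_t|S(\mathbf cx,t)|.
$$
Now apply Lemma \ref{char}.
\end{proof}

\subsection{The Contribution of the Big Cell}
\begin{prop}\label{big}
We have $J_{\mathrm{Big}}\lle|\CM|^2M^{3n/2+1/4}Y^{n(n+2)}q_*^{-1/4}$.
\end{prop}
\begin{proof}
Let $\sigma$ be relevant for $(h,h')$, with $\mathbf c\neq0$. Write $m\mathbf c=d\mathbf a$, with $d\geq1$ an integer and $\mathbf a$ primitive. By \eqref{sizes}, $m'\beta'$ is a positive integer of size $O(M/\tau)$. Since $mm'$ is prime to $q$,
$$
(\beta'\mathbf cx,q_*)\ll dM\tau^{-1}(\mathbf ax,q).
$$
Also $\|\mathbf ah'^1\|\ll|\det h'|^{-1/n}M\tau/d$. Lemma \ref{bilinear} therefore gives
\begin{align*}
|\langle\rho(\sigma)v(h'),v(h)\rangle|^2&\lle q_*^{-1/2}(dM/\tau)^{1/2}\,\|\mathbf ah'^1\|^{n(1+\eps)}\,\|\Psi(h)\|^2E(h')\\
&\lle q_*^{-1/2}M^{n+1/2}\,\frac{\tau^{n-1/2}}{|\det h'|}\,E(h)E(h').
\end{align*}
The fraction is bounded, because $\tau^{n+1}\ll|\det h'|$ and $|\det h'|\geq1/2$. Hence
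$$
\langle\rho(\sigma)v(h'),v(h)\rangle\lle M^{n/2+1/4}q_*^{-1/4}\big(E(h)E(h')\big)^{1/2}.
$$
The proposition follows from Lemmas \ref{count} and \ref{nonconc}.
\end{proof}

\section{Proofs of the Main Results}\label{sec7}

\begin{proof}[Proof of Theorem \ref{A}]
The conductor was computed in Lemma \ref{local}. Recall that $M\ll Y^{n+1}$, and note that
$$
(n+1)\Big(\frac{3n}2+\frac14\Big)+n(n+2)=\frac54(n+1)(2n+1)-1.
$$
So Propositions \ref{diag}, \ref{small} and \ref{big}, together with \eqref{M}, give
$$
|\CM|^{-2}J\lle Y^{-1}\Big(1+Y^{\frac54(n+1)(2n+1)}q_*^{-1/4}\Big).
$$
Choose
$$
Y=q_*^{\frac1{5(n+1)(2n+1)}},
$$
which is allowed because $q^{1/3}\leq q_*\leq q$. Then $|\CM|^{-2}J\lle Y^{-1}$. Propositions \ref{ampl} and \ref{pretrace} give $\CP(\Phi)\lle Y^{-1/2}$, and the same bound holds for $\CP^\dagger(\Phi^\dagger)$. Proposition \ref{trunc} now yields \eqref{main}, after renaming $\eps$. The last assertion of the theorem follows from $q_*\geq q^{1/3}$ and $C(\pi\times\pi')\asymp q^{2n}$.
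\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The conductor of $\omega\omega'$ divides the prime $q$, so by hypothesis it equals $q$. Also $q_*=q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Since $D$ is squarefree, the Galois group of the normal closure of $E$ is generated by transpositions. Being transitive, it is $S_4$, and $\varrho_E$ is its standard representation of dimension three. This representation is irreducible and is induced from a character of a subgroup of index three. By \cite{JPSS79} it corresponds to a cuspidal representation $\pi$ of $\GL(3)$. The conductor of $\pi$ is $|D|$, and its central character is the Kronecker symbol of $D$, which is primitive modulo $|D|$. Apply Theorem \ref{A} with $n=2$, $q=q_*=|D|$, and $\pi'$ generated by $f$.
\end{proof}

\end{document}
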